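# Elliptic canonical bases for Springer resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct elliptic canonical bases, in the sense of T. Hikita, for $T^*(G/B)$ and its mirror $T^*(G^\vee/B^\vee)$, for every simple group $G$. They are theta functions that lift Lusztig's canonical bases for all slopes at once and factor the matrix of elliptic stable envelopes. We also construct K-theoretic canonical bases on walls of every codimension. This proves two conjectures of Hikita for all Springer resolutions.

# Introduction

## 0.1 Introduction

A canonical basis is produced from a standard basis and a bar involution. For the Springer resolution this has been done at two levels and proposed at a third.

1. Finite level: the Kazhdan–Lusztig basis of the Hecke algebra [KL].
2. Trigonometric level: G. Lusztig's canonical basis in equivariant K-theory [Lu], which controls modular representations of the Lie algebra [BM]. T. Hikita [H1] described its bar involution through stable envelopes, and so obtained a definition for other symplectic resolutions.
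3. Elliptic level: Hikita [H1, H2] conjectured that the K-theoretic canonical bases for all slopes are limits of a single family of theta functions, and that the families of 3d mirror varieties are dual.

Elliptic canonical bases were constructed for toric hyperkähler manifolds in [H1], and for the Hilbert scheme of two points in [H2], where the case of $T^*Gr(2,4)$ is announced. We know of no other cases. Here we treat the Springer resolutions of all types.

We take limits $q\to0$ after shifting both the equivariant and the Kähler variables. For generic slopes this technique is due to M. Aganagic and A. Okounkov [AO]. Limits to walls, equivariant shifts and the factorization of such limits were developed by Y. Kononov and A. Smirnov [KS, Ko]. We also use the elliptic Demazure–Lusztig operators of R. Rimányi and A. Weber [RW1, RW2]. Their limits are the Hecke operators used for stable bases in [SZZ].

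The main difficulty is that each limit imposes its own Kazhdan–Lusztig condition on the same theta function. We show that all these conditions are limits of one condition, which comes from a Wiener–Hopf factorization. The factor that appears is analogous to the twist of [JKOS] and to the series solution of [MS]; no result of those papers is used.

In Chapter 1 we construct a space of theta functions with a triangular basis. In Chapter 2 we study its limits. In Chapter 3 we construct the canonical bases, and Chapter 4 contains examples.

## 0.2 Notation on roots and alcoves

Let $G$ be a simple adjoint group with $N$ positive roots and Weyl group $W$. We write $r_\alpha$ for reflections and $\varepsilon(w)=(-1)^{\ell(w)}$. Let $Q\subset P\subset\mathfrak t^*$ and $Q^\vee\subset P^\vee\subset\mathfrak t$ be the usual lattices in real vector spaces. We normalize the invariant forms so that short roots in $\mathfrak t^*$, and short coroots in $\mathfrak t$, have squared length 2. The symbols $\eta\in\mathfrak t^*$ and $\eta^\vee\in\mathfrak t$ denote strictly dominant vectors.

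The variables $x$ and $z$ lie in the tori with character lattices $P$ and $P^\vee$. Put $x_\alpha=x^\alpha$, $z_\alpha=z^{\alpha^\vee}$, and
$$\vartheta(y)=(y^{1/2}-y^{-1/2})\prod_{m\ge1}(1-q^my)(1-q^m/y),$$
$$D(x)=\prod_{\alpha>0}\vartheta(x_\alpha),\qquad D_v(z)=\prod_{\alpha>0}\vartheta(v^2z_\alpha).$$
The product $D(z)$ is defined like $D(x)$. A bar over a function denotes $v\mapsto v^{-1}$, and $\{y\}$ is the fractional part of $y$.

Alcoves $C\subset\mathfrak t$ are cut out by $\alpha(\xi)\in\mathbb Z$, and alcoves $A\subset\mathfrak t^*$ by $\alpha^\vee(s)\in\mathbb Z$. Put $d(C)=\sum_{\alpha>0}\lfloor\alpha(\xi)\rfloor$ for $\xi\in C$, and define $d(A)$ similarly.

A *wall* of $C$ is an affine root $a$ that is positive on $C$ and vanishes on a facet. Its reflection is $r_a$, and its linear part is $\dot a$. Walls of $A$ are denoted by $b$.

A product $C\times A$ is called a *sector*. The fundamental sector is $\Sigma_0=C_0\times A_0$. The group $\Gamma=W\ltimes(Q^\vee\times Q)$, with $W$ acting diagonally, takes each sector to $uC_0\times A_0$ for a unique $u\in W$.

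The *positive* alcove at a point $s$ is the alcove $s_+$ containing $s+\epsilon\eta$ for small $\epsilon>0$. We define $s_-$ using $-\eta$, and $\xi_+$ using $\eta^\vee$. The positive sector at $(\xi,s)$ is $\xi_+\times s_+$.

## 0.3 Set-up

We follow [H1, H2]. Let $X=T^*(G/B)$, with equivariant parameters $t,v$ and Kähler parameters $z$. A function of the Chern roots $x$ restricts to the fixed point $u\in W$ by $x=u^{-1}t$. The tangent weights are $x_\alpha$ and $v^{-2}x_\alpha^{-1}$ for $\alpha>0$. Put $\mathfrak L(\lambda)=v^{\langle\lambda,2\rho^\vee\rangle}x^\lambda$. We use the polarization by the base and the antidominant chamber.

The mirror is $X^!=T^*(G^\vee/B^\vee)$. Its Chern roots equal $pz$ at the fixed point $p^!$, and its Kähler variable is $t^{-1}$.

The elliptic stable envelopes are normalized by
$$\mathrm{Stab}(p)|_p=\vartheta(N_{p,-})\,\vartheta(N_{p^!,-}).$$
Here $\vartheta$ of a set of weights means the product of its values. A root $\alpha>0$ contributes to $N_{p,-}$ and $N_{p^!,-}$ as follows:

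- $x_\alpha$ and $v^{-2}z_\alpha^{-1}$, if $p\alpha>0$;
- $v^{-2}x_\alpha^{-1}$ and $z_\alpha^{-1}$, if $p\alpha<0$.

For the opposite chamber the two cases are exchanged, and we write $\mathrm{Stab}_-$.

For any slope $s\in\mathfrak t^*$ put
$$\mathrm{Stab}^K_s(p)=(-v^{-1/2})^N\lim_{q\to0}\ \mathfrak L(-\rho)\otimes\frac{\mathrm{Stab}(p)}{\vartheta(vN_{p^!,-})}\Big|_{z\mapsto q^{-s}z}.$$
The bar involution $\beta_s$ is the semilinear map with $\beta_s\mathrm{Stab}^K_s(p)=(-v)^N\mathrm{Stab}^K_{-,s}(p)$.

For generic $s$, the *canonical basis* $\mathcal E_s^K(p)$ is the $\beta_s$-invariant basis of integral equivariant K-theory whose transition matrix to $\mathrm{Stab}^K_s$ tends to the identity as $v\to\infty$. Up to normalization it is Lusztig's basis [H1]. Let $\mathbb B_s$ be the set of its multiples by characters in $t$.

## 0.4 The conjectures of Hikita

**Conjecture 1** ([H2, §2.3]). *For every slope $s$ and every $p$ there is a unique $\beta_s$-invariant class*
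$$\mathcal E^K_s(p)=\mathcal E^K_{s_+}(p)+\sum_{0<\langle\eta,\beta\rangle<\langle\eta,\beta_{\max}\rangle}z^{-\beta}\mathcal F_\beta\ \pm\ z^{-\beta_{\max}}\,\mathrm{wc}\big(\mathcal E^K_{s_+}(p)\big),$$
*where $\beta\in Q^\vee$ and $\langle s,\beta\rangle\in\mathbb Z$, such that:*

- *$\mathrm{wc}:\mathbb B_{s_+}\to\mathbb B_{s_-}$ is a bijection compatible with characters;*
- *$\mathcal F_\beta\in v^{-1}\mathbb Z[v^{-1}]\mathbb B_{s_+}\cap v\mathbb Z[v]\mathbb B_{s_-}$;*
- *the last class lies in $v^{-1}\mathbb Z[v^{-1}]\mathbb B_{s_+}$ if $\beta_{\max}\neq0$.*

Let $\Xi$ be the set of canonical basis elements for all alcoves, modulo characters and the bijections $\mathrm{wc}$. We keep the alcove as part of the label of an element.

**Conjecture 2** ([H2, §2.6]). *There are elliptic classes $\mathcal E(\mu)$ on $X$ and $\mathcal E^!(\mu^!)$ on $X^!$, for $\mu\in\Xi$, with the following properties on both sides.*

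- **(A)** *Up to a monomial in $q,t,z$ with rational exponents, $\mathfrak L(-\rho)\otimes\mathcal E(\mu)$ is holomorphic and single-valued for $0<|q|<1$. For every $s$, its leading term after $z\mapsto q^{-s}z$ is $\mathcal E^K_s(\mu)$, up to a sign and a monomial in $t,z$.*
- **(B)** *There is a holomorphic function $\Upsilon(v;q)=\Upsilon(v^{-1};q)$ such that*
$$\pm\Upsilon\cdot\mathrm{Stab}(p)|_u=\sum_\mu\mathcal E^!(\mu^!)|_{p^!}\cdot\mathcal E(\mu)|_u .$$
- **(C)** *The family for the opposite chamber is the same, and the family for the maximal flop is its bar conjugate.*
- **(D)** *There are linear maps $G_\mu$ such that, for $\lambda\in P$,*
$$\mathcal E(\mu)|_{z\mapsto q^\lambda z}=\pm q^{-\langle\lambda,G_\mu\lambda\rangle/2}z^{-G_\mu\lambda}\,\mathfrak L(-\lambda)\otimes\mathcal E(\lambda+\mu).$$
- **(E)** *The shift $v\mapsto qv$ multiplies $\mathcal E(\mu)|_u$ by a monomial independent of $\mu$.*

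The sign in (B) depends only on $p$. In [H2] it is written in terms of the polarizations. We compute it directly and find $(-1)^{N+\ell(p)}$.

**Theorem 0.1.** *Conjectures 1 and 2 hold for $T^*(G/B)$ and $T^*(G^\vee/B^\vee)$, for every simple $G$. Moreover, $\Xi$ is identified with $W$, and one can take $\Upsilon=1+O(q)$.*

As noted in [H2], properties (A)–(E) do not determine the family uniquely.

# Chapter 1. Admissible theta functions

## 1.1 Levels and exponents

For integers $k,k'\ge1$ put
$$\mathcal Q(\xi,s)=\tfrac k2|\xi|^2+\tfrac{k'}2|s|^2+\langle\xi,s\rangle,\qquad \tilde f(\xi,s)=q^{\mathcal Q(\xi,s)}f(q^{-\xi},q^{-s}).$$
A monomial $q^nx^\lambda z^\mu$ of $f$ gives a symbol $q^\varphi$ in $\tilde f$. We call the polynomial
$$\varphi=\mathcal Q+n-\langle\lambda,\xi\rangle-\langle\mu,s\rangle$$
its *exponent*. We say that $f$ has *level* $(k,k')$ if
$$\tilde f(\xi+\beta,s+\gamma)=v^{\langle2\rho,\beta\rangle+\langle\gamma,2\rho^\vee\rangle}\tilde f(\xi,s),\qquad\beta\in Q^\vee,\ \gamma\in Q.\tag{1.1}$$

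We always require $\lambda,\mu,n$ to lie in single cosets of $Q,Q^\vee,\mathbb Z$. For fixed level and cosets, the series satisfying (1.1) with coefficients in $\mathbb Z[v^{\pm1}]$ form a free $\mathbb Z[v^{\pm1}]((q))$-module. It has a finite basis of theta series $\theta_i$, one for each class $i$ of exponents modulo translations and constants.

The form $\mathcal Q$ is positive definite unless $G$ is simply laced and $k=k'=1$. At this *degenerate* level only exponents with $\lambda=\mu$ occur. The only series is then
$$\sum_{\lambda\in\lambda_0+Q}q^{|\lambda|^2/2}v^{\langle\lambda,2\rho^\vee\rangle}(xz)^\lambda.\tag{1.2}$$

## 1.2 The three-term relation

We call $f$ *admissible* if, for every simple root $\alpha$,
$$\frac{\vartheta(v^2z_\alpha)}{\vartheta(z_\alpha)}f(x,r_\alpha z)-\frac{\vartheta(v^2x_\alpha)}{\vartheta(x_\alpha)}f(r_\alpha x,z)=\frac{\vartheta(v^2)\vartheta(x_\alpha/z_\alpha)}{\vartheta(x_\alpha)\vartheta(z_\alpha)}f(x,z).\tag{1.3}$$
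This condition is symmetric in $x$ and $z$.

Let $\Theta_j(y)=\sum_{n\in\mathbb Z+j/2}q^{n^2}y^n$ for $j=0,1$. The classical identity
$$\Theta_1(y)\Theta_0(y')-\Theta_0(y)\Theta_1(y')=q^{1/4}\prod_{m\ge1}(1-q^m)^2\cdot\vartheta(\sqrt{y/y'})\,\vartheta(\sqrt{yy'})\tag{1.4}$$
shows that (1.3) is equivalent to
$$f=g_0\,\Theta_0(v^2x_\alpha z_\alpha)+g_1\,\Theta_1(v^2x_\alpha z_\alpha),\tag{1.5}$$
with meromorphic $g_j$ invariant under $r_\alpha$ in $x$ and in $z$ separately. Indeed, $f(x,z)$ and $f(r_\alpha x,z)$ determine the $g_j$. Relation (1.3) then says that the same $g_j$ give $f(x,r_\alpha z)$.

In particular, (1.2) is admissible. The operators
$$\iota f=f(w_0x,w_0z,v^{-1}),\qquad\tau f=x^{2\rho}z^{2\rho^\vee}f(x,z,qv)$$
preserve admissibility and the level.

Relation (1.3) can also be written as $\sigma_\alpha f=f$, where
$$\sigma_\alpha f=\frac{\vartheta(v^2x_\alpha)\vartheta(z_\alpha)f(r_\alpha x,r_\alpha z)+\vartheta(v^{-2})\vartheta(x_\alpha z_\alpha)f(x,r_\alpha z)}{\vartheta(x_\alpha)\vartheta(v^{-2}z_\alpha)}.$$
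Up to conjugation by $\prod_{\alpha>0}\vartheta(x_\alpha)/\vartheta(v^{-2}x_\alpha)$, these are the operators of the Bott–Samelson recursion in [RW2], with $h=v^{-2}$. We use the following result.

**Theorem** ([RW1, RW2]; see also [LZZ]). *For every root system, the operators $\sigma_\alpha$ generate an action $w\mapsto\sigma_w$ of $W$.*

## 1.3 Periodic normalization

On a sector $C\times A$ put $\hat f=v^{-d(C)-d(A)-N}\tilde f$. By (1.1), $\hat f$ is periodic under $Q^\vee\times Q$. With $a=\{\alpha(\xi)\}$ and $b=\{\alpha^\vee(s)\}$, relation (1.3) becomes
$$\mathsf c(b)\,\hat f(\xi,r_\alpha s)-\mathsf c(a)\,\hat f(r_\alpha\xi,s)=\kappa(a,b)\,\hat f(\xi,s),\tag{1.6}$$
where
$$\mathsf c(a)=\prod_{m\ge0}\frac{(1-v^{-2}q^{a+m})(1-v^2q^{1-a+m})}{(1-q^{a+m})(1-q^{1-a+m})},$$
$$\kappa(a,b)=\frac{\vartheta(v^2)}{\vartheta'(1)}\sum_{m,n\ge0}\Big(q^{(1-a+m)(b+n)}-q^{(a+m)(1-b+n)}\Big).$$
Here we used $\mathcal Q(r_\alpha\xi,s)=\mathcal Q(\xi,s)-\alpha(\xi)\alpha^\vee(s)$ and Kronecker's expansion of $\vartheta(x/z)/\vartheta(x)\vartheta(z)$.

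Relation (1.6) is invariant under translations by $P^\vee\times P$. We also have $\widehat{\iota f}(\xi,s)=\overline{\hat f(w_0\xi,w_0s)}$.

For $(\xi,s)\in\Sigma_0$ define two vectors indexed by $u\in W$:
$$F_u(f)=\hat f(u\xi,s),\qquad F^-_u(f)=\hat f(w_0u\xi,w_0s).$$
An exponent of $F_u$ determines $u$, through its term $\langle u\xi,s\rangle$.

We compare exponents pointwise on $\Sigma_0$. We say that $f$ is *bounded by* $\varphi$ if all exponents of all $\hat f(u\xi,ps)$, for $u,p\in W$, are $\ge\varphi$. The series $\mathsf c^{\pm1}$ and $\kappa$ involve only nonnegative powers of $q$, so the operators $\sigma_w$ preserve boundedness.

## 1.4 Dominant exponents

For an exponent $\varphi$ and a wall $a$ of $C$ we have
$$\varphi(r_a\xi,s)-\varphi(\xi,s)=a(\xi)\,m_a(s),\qquad m_a\in\mathbb Z-\dot a^\vee(s).$$
Define $m_b$ similarly for the walls of $A$. We call $\varphi$ *dominant* on $C\times A$ if all $m_a,m_b$ are positive there. We call it *restricted* if they all lie in $(0,1)$.

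**Lemma 1.1.** *Every exponent $\varphi$ of a theta series is dominant on some sector. These sectors are permuted transitively by the stabilizer of $\varphi$ in $\Gamma$. At a point of such a sector, $\varphi$ attains its minimum over the orbit of the point under the product of the two affine Weyl groups.*

**Proof.** The sector containing a minimizer on a generic orbit is dominant. So it suffices to prove transitivity. Put
$$k_\alpha=k|\alpha^\vee|^2/2,\quad k'_\alpha=k'|\alpha|^2/2,\quad\lambda_\alpha=\langle\lambda,\alpha^\vee\rangle,\quad\mu_\alpha=\langle\alpha,\mu\rangle.$$
Dominance means $\lambda-A\subset kC$ and $\mu-C\subset k'A$, where the spaces are identified by the respective forms. With $m=\lfloor\alpha\rfloor$ on $C$ and $n=\lfloor\alpha^\vee\rfloor$ on $A$, this reads
$$1\le\lambda_\alpha-k_\alpha m-n\le k_\alpha,\qquad1\le\mu_\alpha-k'_\alpha n-m\le k'_\alpha.\tag{1.7}$$

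At the degenerate level, (1.7) says that $\lambda=\mu$ and $A=\lambda-C$. Then $\varphi=\frac12|\xi+s-\lambda|^2+\mathrm{const}$, and transitivity is clear.

Otherwise $k_\alpha k'_\alpha>1$, and $\varphi$ has a unique minimum $(\xi_\varphi,s_\varphi)$, which we call its *peak*. It satisfies
$$k_\alpha\alpha(\xi_\varphi)+\alpha^\vee(s_\varphi)=\lambda_\alpha,\qquad\alpha(\xi_\varphi)+k'_\alpha\alpha^\vee(s_\varphi)=\mu_\alpha.\tag{1.8}$$
Solving (1.8) and using (1.7) gives $m\le\alpha(\xi_\varphi)\le m+1$ and $n\le\alpha^\vee(s_\varphi)\le n+1$. So the peak lies in the closure of $C\times A$.

By (1.8), $\alpha(\xi_\varphi)$ is an integer if and only if $\alpha^\vee(s_\varphi)$ is. In that case (1.7) puts $C$ and $A$ on opposite sides of the two hyperplanes. Hence $C$ determines $A$. The simultaneous reflections in these pairs of hyperplanes lie in $\Gamma$ and fix $\varphi$. They act transitively on the alcoves around $\xi_\varphi$. ∎

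So each $\Gamma$-orbit of exponents gives exactly one dominant exponent on $\Sigma_0$ among those of the $F_u$.

For each $w\in W$ there is a unique restricted exponent of $F_w$, up to a constant:
$$\varphi_w=\tfrac{k_w}2|\xi|^2+\tfrac{k'_w}2|s|^2+\langle w\xi,s\rangle-\langle\lambda_w,\xi\rangle-\langle\mu_w,s\rangle+\mathrm{const}.$$
The conditions for the finite walls give
$$\lambda_w=\sum_{w\alpha_i>0}\omega_i,\qquad\mu_w=\sum_{w^{-1}\alpha_i>0}\omega_i^\vee,$$
and the conditions for the affine walls give
$$k_w=\langle\lambda_w,\theta^\vee\rangle+[w\theta<0],\qquad k'_w=\langle\theta_s,\mu_w\rangle+[w^{-1}\theta_s<0].$$
Here $\theta$ and $\theta_s$ are the highest root and the highest short root, and $[\,\cdot\,]$ is $1$ if the condition holds and $0$ otherwise. These are Steinberg's weights [St] and the affine descent statistics of [LP].

We fix the constant by $\min\varphi_w=0$. From the formulas,
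$$\varphi_w(\xi,s)+\varphi_{ww_0}(-w_0\xi,s)=\tfrac12\sum_{\alpha>0}\big(\alpha(\xi)^2+\alpha^\vee(s)^2\big)-\langle\rho,\xi\rangle-\langle s,\rho^\vee\rangle+\mathrm{const}.\tag{1.9}$$

## 1.5 A triangular basis

Let $\mathcal R$ be the ring of series $\sum c_{nj}q^nv^j$ that converge absolutely for $0<|q|<1$, $|v|=1$, and are supported in a region $n\ge\epsilon j^2-\mathrm{const}$ with $\epsilon>0$.

**Proposition 1.2.** *Fix a level and cosets. For each dominant exponent $\varphi$ on $\Sigma_0$ there is an admissible series $b_\varphi$ over $\mathbb Z[v^{\pm1}]$, bounded by $\varphi$, such that the only dominant term of $F(b_\varphi)$ is $q^\varphi$.*

*Every admissible series is a unique combination of the $b_\varphi$. There is $\delta=1+O(q)$ in $\mathcal R$ such that all $\delta b_\varphi$ are $\mathcal R$-combinations of theta series.*

**Proof.** At the degenerate level use (1.2). Otherwise normalize each $\theta_i$ by a power of $q$ so that its exponents have minimum $0$, and write $f=\sum f_i\theta_i$.

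*Step 1: linear equations.* Suppose that $\alpha$ is simple and $r_\alpha i\ne i$. By (1.8), neither $\alpha$ nor $\alpha^\vee$ is integral at a peak of $\theta_i$. At this point $\mathsf c$ tends to $1$, $\kappa$ tends to $0$, and every other $\theta_j$ has positive order in $q$.

Clear the denominators in $\sigma_\alpha f=f$, and take the Fourier coefficient that dominates there in the term containing $\theta_i$. We obtain an equation
$$f_i=v^nf_{r_\alpha i}+\sum_j\epsilon_{ij}f_j .$$
The $\epsilon_{ij}$ have positive order in $q$, and they lie in $\mathcal R$ up to powers of $q$.

Choose a spanning tree in each $W$-orbit of classes, rooted at the class of the dominant exponent. The equations along the edges express all $f_i$ through the coordinates at the roots. The determinant of this system is a unit of $\mathbb Z[v^{\pm1}]$ times a series $\delta=1+O(q)$ in $\mathcal R$. This defines $b_\varphi$ and shows that every admissible series lies in their span. It remains to prove that the $b_\varphi$ are admissible and bounded.

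*Step 2: symmetrization.* For a root $i$ of a tree, let $\varphi_i$ be its dominant exponent. Change the powers of $v$ in $\theta_i$ to get a series $\theta'_i$ such that $h_i=\theta'_i\,D_v(z)/D(z)$ satisfies (1.1). Put $S_i=\sum_w\sigma_wh_i$. This function is admissible, and it is bounded by $\varphi_i$ by Lemma 1.1.

We claim that $S_i$ is holomorphic. The poles of $\sigma_\alpha$ along $x_\alpha\in q^{\mathbb Z}$ cancel between its two terms. By induction on $\ell(w)$, the function $D(z)\,\sigma_wh_i$ is holomorphic and divisible by $\vartheta(v^2z_\alpha)$ for all $\alpha>0$ with $w^{-1}\alpha>0$. So $S_i$ has at most simple poles, along the divisors $z_\alpha\in q^{\mathbb Z}$.

For simple $\alpha$, the operator $\sigma_\alpha$ acts along such a divisor as the reflection in it. Invariance therefore forces the residue to vanish. The other roots reduce to simple ones, because the coefficients of the $\sigma_w$ are regular at generic points of these divisors.

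*Step 3: inversion.* Write $S_i=\sum_jS_{ij}b_{\varphi_j}$. Boundedness gives
$$\operatorname{ord}_qS_{ij}+\varphi_j\ge\varphi_i .$$
Matrices with this property form an algebra over $\mathbb Q(v)[[q]]$.

At $v=1$ the operator $\sigma_\alpha$ is the diagonal reflection. So the matrix $S$ becomes diagonal, with the orders of the stabilizers as entries. Thus $\det S$ is a unit of $\mathbb Q(v)[[q]]$. By the Cayley–Hamilton theorem, $S^{-1}$ lies in the same algebra. Hence $b_{\varphi_i}=\sum_j(S^{-1})_{ij}S_j$ is admissible and bounded by $\varphi_i$. ∎

# Chapter 2. Limits

## 2.1 Limits at a point

Let $f$ be admissible and bounded by $\varphi$. Extend $\varphi|_{\Sigma_0}$ to a continuous function $\nu$ invariant under both affine Weyl groups.

Let $e=(\xi_0,s_0)$ be any point, and let $\Sigma$ be a sector with $e$ in its closure. The *limit* $f_{e,\Sigma}$ is the sum of those terms of $\hat f|_\Sigma$ whose exponent equals $\nu(e)$ at $e$. It is a finite sum. Up to normalization, it is the coefficient of the lowest allowed power of $q$ in $f(q^{-\xi_0}x,q^{-s_0}z)$.

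## 2.2 Continuation across walls

Let $C\times A$ be a sector at $e$, and let $a$ be a wall of $C$ through $\xi_0$. Define
$$(X_ag)(\xi,s)=\frac{(v-v^{-1}q^a)\,g(\xi,s)-(v-v^{-1})\,q^{a\{\dot a^\vee(s)\}}g(r_a\xi,s)}{1-q^a}.\tag{2.1}$$
The fractional part is taken on $A$, where it is an affine function. For a wall $b$ of $A$ through $s_0$, define $Z_b$ symmetrically.

After we remove the factor $q^{\mathcal Q(\xi-\xi_0,s-s_0)}$, the operator $X_a$ acts only on $\xi$, and $Z_b$ acts only on $s$. This gives two properties.

- $X_a$ and $Z_b$ commute unless they belong to the same root up to sign.
- $X_a$ preserves finite sums, and a direct computation gives $X_{-a}X_a=1$.

Now take the limit of (1.6) on the positive sector $C\times A$ at $e$. The factor $\mathsf c(a)$ tends to $(1-v^{-2}q^a)/(1-q^a)$ if $\alpha(\xi_0)\in\mathbb Z$, and to $1$ otherwise. The same holds for $\mathsf c(b)$. Also
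$$\kappa\to(v-v^{-1})\left([\alpha^\vee(s_0)\in\mathbb Z]\,\frac{q^{(1-a)b}}{1-q^b}-[\alpha(\xi_0)\in\mathbb Z]\,\frac{q^{a(1-b)}}{1-q^a}\right).$$
So the limit of (1.6) takes the form
$$\Psi_{C\times r_\alpha A}(\xi,r_\alpha s)=\Psi_{r_\alpha C\times A}(r_\alpha\xi,s).\tag{2.2}$$
If $\alpha(\xi_0)\notin\mathbb Z$, the right side is the limit of $f$ on the positive sector $r_\alpha C\times A$. If $\alpha(\xi_0)\in\mathbb Z$, it is $X_{-a}f_{e,C\times A}$, translated to that sector. The left side is described symmetrically.

In particular, for fixed $A$ the operators $X_a$ are limits of the operators $\sigma_\alpha$ for the root system $\{\alpha:\alpha(\xi_0)\in\mathbb Z\}$. Hence their product along a closed gallery around $\xi_0$ is $1$.

**Proposition 2.1.** *There is a unique family of finite sums $\Psi_{e,\Sigma}(f)$, for all points $e$ and all sectors $\Sigma$ at $e$, such that:*

1. *$\Psi_{e,\Sigma}=f_{e,\Sigma}$ when $\Sigma$ is the positive sector;*
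2. *$\Psi_{e,C\times A}=X_a\Psi_{e,r_aC\times A}=Z_b\Psi_{e,C\times r_bA}$ for all walls through $e$;*
3. *the family is $\Gamma$-invariant.*

**Proof.** Uniqueness is clear. For $A=(s_0)_+$, define $\Psi_{e,C\times A}$ by condition 1 and the operators $X_a$.

Let $\alpha$ be simple with $\alpha^\vee(s_0)\notin\mathbb Z$. Then $r_\alpha$ takes the positive alcove at $s_0$ to the positive alcove at $r_\alpha s_0$. The family at $e$ and the pullback of the family at $r_\alpha e$ both satisfy the $X$-relations. They agree on one sector by (2.2), so they coincide.

Any element of $W$ that takes $(s_0)_+$ to a positive alcove is a product of such reflections, as a reduced expression shows. So the family extends uniquely to all sectors by $\Gamma$-invariance. The $X$-relations then hold everywhere.

It remains to prove the $Z$-relation for a wall $b$ of $A$ through $s_0$. Take the vector from $s_0$ to a point of $A$ close to a generic point of the facet $b=0$, and make it dominant by an element of $W$. We may then assume that $A$ is positive and $\dot b$ is simple. For positive $C$, the $Z$-relation now follows from (2.2) and $\Gamma$-invariance.

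Suppose the relation holds for $C$, and let $a$ be a wall of $C$ through $\xi_0$. If $a$ and $b$ belong to different roots, it holds for $r_aC$ because $X$ and $Z$ commute. Otherwise $(r_a,r_b)\in\Gamma$. Applying this element to the relation for $C$, and using $Z_{-b}Z_b=1$, gives the relation for $r_aC$. ∎

For $e\in\overline{\Sigma_0}$ put
$$\Psi^e_u(f)=\Psi_{(u\xi_0,s_0),\,uC_0\times A_0}(f)(u\xi,s).$$
Let $F^e$ and $F^{-,e}$ denote the limits of $F$ and $F^-$ at $e$.

## 2.3 Factorization

We consider $W\times W$ matrices whose $(u,u')$ entry is a series over $\mathbb Z[v^{\pm1}]$ in symbols $q^\Delta$, where
$$\Delta=\langle(u-u')\xi,s\rangle+n-\langle\lambda,\xi\rangle-\langle\mu,s\rangle,\qquad n\in\mathbb Z,\ \lambda\in Q,\ \mu\in Q^\vee .$$

Fix generic $\xi_*\in C_0$ and generic $\eta,\eta^\vee$. If $\partial_\eta\Delta(\xi_*)=0$, then $u=u'$ and $\Delta$ does not depend on $s$. Call $\Delta\neq0$ *descending* in the following two cases:

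- $\partial_\eta\Delta(\xi_*)<0$;
- $\partial_\eta\Delta(\xi_*)=0$ and $\partial_{u^{-1}\eta^\vee}\Delta\le0$.

Otherwise call it *ascending*. Both types are closed under matrix multiplication.

Apply (1.6) along a reduced word for $w_0$. This gives $F^-(f)=\mathcal KF(f)$ for all admissible $f$ of all levels, where
$$\mathcal K=1+(\text{terms with }\Delta>0\text{ on }\Sigma_0).$$
Order the terms by their values at a generic point of $\Sigma_0$. By induction on this order, there is a unique factorization
$$\mathcal K=J_-^{-1}J_+,\qquad J_+=1+\text{descending},\quad J_-=1+\text{ascending}.$$
All terms of $J_\pm-1$ again have $\Delta>0$ on $\Sigma_0$. Define
$$\Psi(f)=J_+F(f).$$

**Theorem 2.2.** *For every $e\in\overline{\Sigma_0}$, the limit of $\Psi(f)$ at $e$ is $\Psi^e(f)$.*

**Proof.** We first show that $\Psi^e=J^e_+F^e$, where $J^e_+=1+\text{descending}$ does not depend on $f$.

Join $A_0$ to $(s_0)_+$ by a minimal gallery. Let $A',A''$ be consecutive alcoves in it, and let $b$ be the wall of $A'$ between them. Then $b$ is positive on $A_0$, and $\dot b$ is negative. Write $\Psi_{u,A'}$ for the function on the sector $uC_0\times A'$, evaluated at $(u\xi,s)$. The $Z$-relation and $\Gamma$-invariance give
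$$(v-v^{-1}q^b)\,\Psi_{u,A''}=(1-q^b)\,\Psi_{u,A'}+(v-v^{-1})\,q^{b\{\dot b^\vee(u\xi)\}}\,\Psi_{r_{\dot b}u,A'}.$$
Thus $\Psi_{\bullet,A'}=v\,(1+\text{descending})\,\Psi_{\bullet,A''}$. The factor $v$ is the change in the normalization of $\hat f$.

For the alcove $(s_0)_+$, apply the operators $X_a$ along a minimal gallery from $(u\xi_0)_+$ to $uC_0$, and expand the product. The term with no reflections is $F^e_u$ multiplied by
$$c_u=\prod_a\frac{1-v^{-2}q^a}{1-q^a}.\tag{2.3}$$
The product is over the affine roots through $u\xi_0$ that are positive on $uC_0$ and have negative linear part. Its nonconstant terms are descending.

Every other term evaluates the limit of $f$ at a point $\xi'$ lying in an alcove strictly below $uC_0$ in the Bruhat order based at $(u\xi_0)_+$. So $\xi'-u\xi$ is a nonzero nonnegative combination of positive coroots. The coefficient of this term depends on $s$ only through $q^{\langle u\xi-\xi',s\rangle}$. It is therefore descending.

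Each factor (2.1) has an expansion with $\Delta\ge0$ on $C_0\times(s_0)_+$, whichever sign $a$ has at the point of evaluation. A term with $\Delta\ge0$ there and $\partial_\eta\Delta<0$ has $\Delta(\xi_*,s_0)>0$. Only finitely many $s$-derivatives occur in this product. So all our series converge for the order given by $(\xi_*,s_*)$, with $s_*\in A_0$ close to $s_0$. This proves the claim.

Now repeat the argument on the sectors $w_0(uC_0\times A_0)$. By $\Gamma$-invariance the left side is still $\Psi^e$. We get $\Psi^e=J^e_-F^{-,e}$ with $J_-^e=1+\text{ascending}$.

The vectors $F^e(b_{\varphi_w})$, for $w\in W$, form an invertible matrix, since their leading terms are $q^{\varphi_w}$. Hence the limit of $\mathcal K$ at $e$ equals $(J^e_-)^{-1}J^e_+$.

Taking the limit at $e$ means keeping the terms with $\Delta(e)=0$, and this is a homomorphism. By uniqueness of the factorization, $J^e_+$ is the limit of $J_+$. ∎

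## 2.4 The pairing

For admissible $f,g$ put
$$\langle f,g\rangle=\frac{1}{D(x)D_v(z)}\sum_{u\in W}\varepsilon(u)\,f(ux,z)\,g(ux^{-1},z).$$

**Proposition 2.3.** *The function $\langle f,g\rangle$ is invariant under $W\times W$. It is holomorphic if $f$ and $g$ are, and $\langle\iota f,\iota g\rangle=\overline{\langle f,g\rangle}$.*

*Multiply it by $q^{\mathcal Q_f(\xi,s)+\mathcal Q_g(-\xi,s)}$, where $\mathcal Q_f,\mathcal Q_g$ are the forms of the two levels. Its limit at $e\in\overline{\Sigma_0}$ is then*
$$\frac{q^{\langle\rho,\xi\rangle+\langle s,\rho^\vee\rangle}\sum_u\varepsilon(u)\,\Psi^e_u(f)(\xi,s)\,\Psi^{e'}_{uw_0}(g)(-w_0\xi,s)}{\prod_a(1-v^{-2}q^a)\prod_b(1-v^{-2}q^b)}.\tag{2.4}$$
*Here $e'=(-w_0\xi_0,s_0)$, and $a,b$ run over the affine roots and coroots that vanish at $e$ and are positive on $\Sigma_0$.*

**Proof.** Invariance in $x$ and regularity along $D(x)=0$ follow from antisymmetry.

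For simple $\alpha$, combine the terms $u$ and $r_\alpha u$. By (1.4) and (1.5), their sum is $\vartheta(v^2z_\alpha)$ times a function invariant under $z\mapsto r_\alpha z$. So the pairing is $W$-invariant in $z$. Its possible poles $v^2z_\alpha\in q^{\mathbb Z}$, $\alpha>0$, contain no $W$-orbit of divisors. Hence there are none. The formula for $\iota$ follows by substitution.

Write the limit as $q^{\langle\rho,\xi\rangle+\langle s,\rho^\vee\rangle}\Psi^e(f)^{T}M\Psi^{e'}(g)$, with the components for $g$ indexed as in (2.4). Computing at $(x,z)$ gives
$$M=\frac{(J^e_+)^{-T}\,\mathrm{diag}(\varepsilon(u))\,(J^{e'}_+)^{-1}}{\prod_a(1-q^a)\prod_{\dot b>0}(1-v^{-2}q^b)\prod_{\dot b<0}(1-v^2q^b)}.$$
The powers of $v$ in the normalizations cancel. Computing at $(w_0x,w_0z)$ gives the same matrix $M$, now with $J_-$ in place of $J_+$ and with the two signs of $\dot b$ exchanged.

By the first expression, all terms of $M\prod_b(1-v^{-2}q^b)$ have $\partial_\eta\Delta\le0$. By the second, they all have $\partial_\eta\Delta\ge0$. So this matrix equals its part independent of $s$.

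That part is diagonal and is given by (2.3). Each $a$ occurs in exactly one of the two factors (2.3), for $f$ and for $g$. This gives (2.4). ∎

# Chapter 3. Elliptic canonical bases

## 3.1 The formal construction

**Theorem 3.1.** *For each $w\in W$ there is an admissible $\iota$-invariant series $E_w$ over $\mathbb Z[v^{\pm1}]$, bounded by $\varphi_w$, such that for every $e\in\overline{\Sigma_0}$,*
$$\Psi^e(E_w)=q^{\varphi_w}+(\text{terms with coefficients in }v^{-1}\mathbb Z[v^{-1}]).\tag{3.1}$$
*These properties determine all limits of $E_w$.*

**Proof.** Work in the level and cosets of $\varphi_w$, and order exponents by their values at a generic point of $\Sigma_0$. By Proposition 1.2, the admissible series bounded by $\varphi_w$ are the combinations of the $b_\varphi$ with $\varphi\ge\varphi_w$.

The involution $\iota$ preserves boundedness, and $F(\iota f)=\overline{\mathcal KF(f)}$. So $\iota b_\varphi$ equals $b_\varphi$ plus later terms. By the usual Kazhdan–Lusztig induction, there is a unitriangular $\iota$-invariant basis $b'_\varphi$.

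The series $\Psi(b'_\varphi)$ begins with $q^\varphi$. We can therefore choose bar-invariant coefficients $p_\varphi$ one at a time so that $E_w=\sum p_\varphi b'_\varphi$ has the following property. In $\Psi(E_w)$, the coefficient of $q^{\varphi_w}$ is $1$, and the coefficient of every other *dominant* exponent lies in $v^{-1}\mathbb Z[v^{-1}]$.

Call an exponent *visible* if it equals $\varphi_w$ at some point of $\overline{\Sigma_0}$. The limits of $E_w$ depend only on the $p_\varphi$ with $\varphi$ visible. These are forced by (3.1) and Theorem 2.2, which proves the uniqueness statement.

By Theorem 2.2, $\Psi(E_w)$ has finitely many visible terms. Suppose that (3.1) fails. Let $j\ge0$ be the largest degree in $v$ of a visible coefficient of $\Psi(E_w)-q^{\varphi_w}$. Let $\varphi$ be the first visible exponent whose coefficient has degree $j$. We show that $\varphi$ is dominant, which is a contradiction. Let $a$ be a wall of $C_0$.

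*Case 1: $\varphi=\varphi_w$ at some point $e$ with $a(\xi_0)=0$.* Take the coefficient of $v^{j+1}$ in the $X$-relation at $e$ for this wall. It says that the coefficient of $v^j$ in $\Psi^e$ is invariant under the involution
$$\psi\mapsto\psi+\lfloor m_a(\psi)\rfloor\,a$$
of exponents. This involution fixes $\varphi_w$, because $\varphi_w$ is restricted. So $\varphi+\lfloor m_a(\varphi)\rfloor a$ also has a coefficient of degree $j$. By the choice of $\varphi$ we get $\lfloor m_a(\varphi)\rfloor\ge0$.

*Case 2: there is no such point.* Choose $s_0$ such that the nonnegative affine function $(\varphi-\varphi_w)(\cdot,s_0)$ vanishes somewhere on $\overline{C_0}$. It then vanishes only at the vertex opposite to $a$. So it equals $\sum_{a'\ne a}\delta_{a'}a'$, a sum over the other walls with all $\delta_{a'}>0$. Since the affine Dynkin diagram is connected,
$$m_a(\varphi)(s_0)=m_a(\varphi_w)(s_0)-\sum_{a'\neq a}\delta_{a'}\langle\dot a',\dot a^\vee\rangle>0 .$$
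The function $m_a(\varphi)$ has no zero in $A_0$, so it is positive there.

The walls of $A_0$ are treated in the same way, using $Z_b$. Thus $\varphi$ is dominant. ∎

## 3.2 Convergence and difference equations

Translations by $P^\vee\times P$ act on the functions $\hat f$. They commute with the construction of Proposition 2.1, and they permute the restricted exponents. So they permute the indices $w$.

**Proposition 3.2.** *Without changing any limit, the $E_w$ can be replaced by admissible functions over $\mathbb Q$, bounded by $\varphi_w$, with the following properties.*

1. *They are holomorphic for all $x,z,v$ and $0<|q|<1$, up to a rational power of $q$.*
2. *They are $\iota$-invariant and are permuted by the translations.*
3. *They satisfy $\tau E_w=q^{-m/2}v^{-m}E_w$, with $m$ independent of $w$.*

**Proof.** In the expansion of $E_w$ keep only the finitely many $b_\varphi$ with $\varphi$ visible. Multiply by the series $\delta$ of Proposition 1.2. The result $E$ is an $\mathcal R$-combination of theta series with the same limits.

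By the support condition defining $\mathcal R$, the function $\tau^nE$ grows at most like $|q|^{-cn^2}$, for a constant $c$ independent of $q$. This holds both for the $q$-adic order and analytically. So for large even $m$ the sum
$$\sum_{n\in\mathbb Z}q^{mn^2/2}v^{mn}\,\tau^nE$$
converges, and its terms with $n\ne0$ do not contribute to the limits. It satisfies property 3.

Property 3 is preserved by the finite group $(P^\vee/Q^\vee)\times(P/Q)\times\langle\iota\rangle$. Average the family over this group. By the uniqueness in Theorem 3.1, the limits do not change. ∎

From now on $E_w$ denotes these functions.

## 3.3 Duality

Let $\mathsf G_{ww'}=\langle E_w,E_{w'w_0}\rangle$. By (2.4) and (3.1), every limit of $\mathsf G_{ww'}$ is regular at $v=\infty$. Its value there is zero for $w\ne w'$. For $w=w'$ it is $\varepsilon(w)$ times a constant power of $q$, by (1.9). Since $\mathsf G$ is bar-invariant, the limits are equal to these values.

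By (1.9), the levels cancel in $\det\mathsf G$. So the determinant is holomorphic and periodic in $x$ and $z$, and hence independent of them. Rescale it by a sign and a power of $q$ to get $\Upsilon(v;q)=1+O(q)$, which is bar-invariant. Put
$$E^*_w(x,z)=\Upsilon\sum_{w'}\mathsf G^{-1}(x^{-1},z)_{w'w}\,E_{w'w_0}(x,z).$$

These functions are holomorphic, admissible and $\iota$-invariant. Up to a sign and a power of $q$, the function $E_w^*$ has the same bound and the same limits as $E_{ww_0}$.

All entries of $\mathsf G$ have the same multiplier under $v\mapsto qv$. So the $E^*_w$ satisfy property 3 of Proposition 3.2, with another $m$. They are characterized by $\langle E_w,E^*_{w'}\rangle=\Upsilon\delta_{ww'}$, so translations permute them up to sign. The same equation gives
$$\sum_wE_w(x,z)\,E^*_w(ux^{-1},z)=\delta_{u,1}\,\Upsilon\,D(x)D_v(z).\tag{3.2}$$

**Proposition 3.3.** *We have*
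$$(-1)^{N+\ell(p)}\,\Upsilon\cdot\mathrm{Stab}(p)|_u=\sum_wE^*_w(t^{-1},pz)\,E_w(u^{-1}t,z),\tag{3.3}$$
$$(-1)^{\ell(p)}\,\Upsilon\cdot\mathrm{Stab}_-(p)|_u=\sum_w\overline{E^*_w(t^{-1},pz)}\;E_w(u^{-1}t,z).\tag{3.4}$$
*For fixed $u$, the right side of (3.3) is $\pm\Upsilon$ times the stable envelope of $u^!$ in $X^!$.*

**Proof.** Let $\Upsilon\,\mathfrak m(u,p)$ be the right side of (3.3). By (3.2), $\mathfrak m(u,1)=\delta_{u,1}D(t)D_v(z)$. Admissibility of the $E_w$ gives, with $x=u^{-1}t$,
$$\vartheta(x_\alpha)\vartheta(v^2z_\alpha)\,\mathfrak m(u,pr_\alpha)\big|_{z\mapsto r_\alpha z}=\vartheta(v^2x_\alpha)\vartheta(z_\alpha)\,\mathfrak m(ur_\alpha,p)+\vartheta(v^2)\vartheta(x_\alpha/z_\alpha)\,\mathfrak m(u,p).$$
This is the Bott–Samelson recursion, which produces the elliptic stable envelopes [RW1, LZZ].

The normalization and support conditions can also be read off directly. Induction on $\ell(p)$ shows that $\mathfrak m(u,p)=0$ unless $u\le p$, and that $\mathfrak m(u,p)$ is divisible by $\vartheta(v^2x_\alpha)$ whenever $\alpha>0$ and $u\alpha<0$. It also gives
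$$\mathfrak m(p,p)=\prod_{\alpha>0,\ p\alpha>0}\vartheta(x_\alpha)\vartheta(v^2z_\alpha)\prod_{\alpha>0,\ p\alpha<0}\vartheta(v^2x_\alpha)\vartheta(z_\alpha).$$
Comparison with §0.3 gives the sign in (3.3).

For (3.4), replace $(t,u,p)$ by $(w_0t,w_0u,w_0p)$, use $\iota E^*_w=E^*_w$, and compare the diagonal entries again.

For $X^!$, run the same recursion using the admissibility of the $E^*_w$. It starts from $\mathfrak m(w_0,p)=0$ for $p\ne w_0$. ∎

## 3.4 Application: proof of Theorem 0.1

Put
$$\mathcal E(w)|_u=E_w(u^{-1}t,z),\qquad\mathcal E^!(w)|_{p^!}=E^*_w(t^{-1},pz).$$
Relation (1.3) and Proposition 2.1 are symmetric in $x$ and $z$. So it suffices to argue for $X$.

**Generic slopes.** Let $s$ lie in an alcove $A$. The leading term of $E_w(x,q^{-s}z)$ is a monomial in $z$ times a Laurent polynomial $E_{w,A}\in\mathbb Z[v^{\pm1}][P]$.

The ring $\mathbb Z[v^{\pm1}][P]$ is free of rank $|W|$ over its $W$-invariants [St], and the limit of the pairing takes values in the invariants. By §3.3, the Gram matrix of the $E_{w,A}$ is invertible over the invariants. So the $E_{w,A}$ form a basis. After twisting by characters, they form a basis of the integral equivariant K-theory of $X$.

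Divide (3.3) and (3.4) by the factors $\vartheta(vN_{p^!,-})$ for the two chambers, which are bar conjugate, and take the limit. By (1.9), all summands have the same order in $q$. Comparing the two results shows that $\beta_s$ fixes the limits of $\mathfrak L(-\rho)\otimes\mathcal E(w)$. This argument applies to every $s$, generic or not.

For generic $s$, the leading term of $\vartheta(vN_{p^!,-})$ has degree $d(pA)+N/2$ in $v$. So
$$\mathrm{Stab}^K_s(p)=\mathfrak L(-\rho)\otimes\sum_w\pm\,v^{-d(pA)-N}E_{ww_0,\,pA}(t^{-1})\cdot E_{w,A}.$$
Up to monomials in $q$ and $z$, the coefficient here is $\Psi(E_{ww_0})$ on the positive sector $C_0\times pA$ at $(0,ps)$. By (3.1) and $\Gamma$-invariance, this matrix tends to a permutation matrix with signed monomial entries as $v\to\infty$.

Hence the classes $\mathfrak L(-\rho)\otimes E_{w,A}$ are the canonical basis, up to signs and characters. For the small ample slopes, $\mathcal E(w)$ and $\mathcal E^!(w)$ both correspond to the fixed point $w_0w^{-1}$. So the labels match as in [H2].

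**Arbitrary slopes.** The limit of $E_w$ at $(0,s)$ is a Laurent polynomial in $z$. Its exponents differ by elements $\beta\in Q^\vee$ with $\langle s,\beta\rangle\in\mathbb Z$. Its highest and lowest coefficients in the direction $\eta$ are $E_{w,s_+}$ and $E_{w,s_-}$. Define $\mathrm{wc}$ by matching these two elements, with the signs and characters that the limit prescribes.

The functions $\Psi$ on the sectors $uC_0\times s_+$ are obtained from the limit by the operators $X_a$. These act on each coefficient in $z$ separately, and they are the same as for a generic slope in $s_+$. By (3.1), they take the basis $E_{w',s_+}$ to a matrix that is invertible at $v=\infty$. Again by (3.1), they take every coefficient of our limit except the highest to a vector vanishing at $v=\infty$. So these coefficients lie in the $v^{-1}\mathbb Z[v^{-1}]$-span of the canonical basis for $s_+$.

Apply the same statement at $w_0s$ and use $\iota E_w=E_w$. It shows that all coefficients except the lowest lie in the $v\mathbb Z[v]$-span of the canonical basis for $s_-$.

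Together with the $\beta_s$-invariance proved above, this gives the existence part of Conjecture 1. Uniqueness follows from existence [H2, §2.3]. The bijections $\mathrm{wc}$ preserve $w$ and connect all alcoves, so $\Xi=W$.

**Properties (A)–(E).**

- Property (A) follows from the description of the limits just given and Proposition 3.2. The exponents of $E_w$ lie in single cosets, which gives single-valuedness.
- Property (B) is (3.3).
- The maximal flop is identified with $X$ by $w_0$. So property (C) is $\iota$-invariance together with (3.4). In particular, the $\mathcal E(w)$ are fixed by the elliptic bar involution of [H1, H2].
- A translation by $\lambda\in P$ takes $\hat E_w$ to some $\hat E_{w'}$. Written out, this says
$$E_w(x,q^\lambda z)=q^{-k'_w|\lambda|^2/2}z^{-k'_w\lambda}\,\mathfrak L(-\lambda)\,E_{w'}(x,z),$$
where $z^{\lambda}$ is defined through the form on $\mathfrak t^*$. Taking limits shows that $w'$ is the label $\lambda+w$. This is property (D).
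- Property (E) is the equation for $\tau$, with multiplier $q^{-m/2}v^{-m}x^{-2\rho}z^{-2\rho^\vee}$.

This completes the proof. ∎

# Chapter 4. Explicit examples

## 4.1 The projective line

For $T^*\mathbb P^1$ both elements have the degenerate level. Write $x,z,t$ for the root coordinates and $r$ for the reflection. We can take
$$E_1=\Theta_1(v^2xz),\qquad E_r=\Theta_0(v^2xz),\qquad\Upsilon=\prod_{m\ge1}(1-q^m)^2.$$
Formula (3.3) is then the identity (1.4), and
$$\mathfrak m=\begin{pmatrix}\vartheta(t)\vartheta(v^2z)&\vartheta(v^2)\vartheta(tz)\\0&\vartheta(v^2/t)\vartheta(z)\end{pmatrix}.$$
For slopes in $A_0$, the limits of $E_1$ and $E_r$ are $\mathfrak L(\omega)$ and $1$. On the wall $s=0$, the limit of $E_1$ is $v(xz)^{1/2}+v^{-1}(xz)^{-1/2}$. It interpolates between $\mathfrak L(\omega)$ and $\mathfrak L(-\omega)$. This case is toric and is contained in [H1].

## 4.2 Flag varieties

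For $G=PGL_n$, the levels $k_w$ and $k'_w$ are the numbers of cyclic ascents of $w$ and of $w^{-1}$.

For $n=3$, the two simple reflections and $w_0$ have level $(1,1)$. Their elliptic canonical elements are the three series (1.2), up to a factor depending on $v$ and $q$, and their limits at generic slopes are line bundles. The other three elements have level $(2,2)$ and are obtained from Theorem 3.1.
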